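\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\caK}{\mathcal{K}}
\newcommand{\wh}{\widehat}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\newtheorem{example}[prop]{Example}
\newtheorem{question}[prop]{Question}

\begin{document}

\title[$K$-theory of full group $C^*$-algebras]{$K$-theory of the full $C^*$-algebras of $\SL(n,\C)$ and $\SL(n,\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the $K$-theory of the full group $C^*$-algebras of $\GL(n)$ and $\SL(n)$ over $\R$ and $\C$, for every $n$. The groups are free abelian, with bases indexed by explicit products of Speh representations and complementary series. In particular we determine all the classes annihilated by the regular representation.
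\end{abstract}

\maketitle

\section{introduction}
\label{s:intro}

The reduced $C^*$-algebra of a real reductive group $G$ sees only the tempered representations, and its $K$-theory is given by the Connes--Kasparov isomorphism \cite{pp,wa,la}. The full $C^*$-algebra sees the entire unitary dual. The regular representation $\lambda$ relates the two by an extension
\[
0\longrightarrow J(G)\longrightarrow C^*(G)\stackrel{\lambda}{\longrightarrow} C^*_r(G)\longrightarrow 0 .
\]
For $\mathrm{SO}_0(n,1)$ and $\mathrm{SU}(n,1)$ the ideal $J(G)$ has trivial $K$-theory \cite{ka,jk}. This fails for simple groups of higher rank: property (T) provides a Kazhdan projection in $J(G)$, whose class is nonzero (see \cite{va1}). The Baum--Connes conjecture does not predict what other classes there are, and no general formula for $K_*(C^*(G))$ is known.

In this paper we solve the problem for the real and complex general and special linear groups of every rank.

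To state the answer, let $\F$ be $\R$ or $\C$, and introduce the set of labels
\[
\Lambda=\Z \quad (\F=\C),\qquad \Lambda=\{+,-,1,2,3,\dots\}\quad (\F=\R).
\]
Put $d(a)=2$ if $\F=\R$ and $a$ is a positive integer, and $d(a)=1$ otherwise. For $a\in\Lambda$ and $k\ge1$ take commuting symbols
\[
x_{a,k}\ \text{ of size $kd(a)$ and dimension $1$},\qquad
y_{a,k}\ \text{ of size $2kd(a)$ and dimension $2$}.
\]
The first stands for the unitary twists of a Speh representation, and the second for the twists of the associated complementary series (Section \ref{s:dual}). When $\F=\R$ and $k\ge 3$ we identify $y_{+,k}$ with $y_{-,k}$. Size and dimension extend additively to monomials.

\begin{definition}
\label{d:adm}
A monomial $\frm$ in these symbols is \emph{admissible} if
\begin{enumerate}
\item[(a)] no $x_{a,k}$ occurs more than once;
\item[(b)] no $x_{a,2}$ and no $y_{a,1}$ occurs; and
\item[(c)] in case $\F=\R$, no $x_{1,k}$ with $k\ge3$ occurs.
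\end{enumerate}
It is \emph{tempered} if it involves only symbols $x_{a,1}$.
\end{definition}

\begin{theorem}
\label{t:gl}
Let $G=\GL(n,\F)$. Then $K_i(C^*(G))$ is free abelian, with a basis indexed by the admissible monomials $\frm$ of size $n$ with $\dim\frm\equiv i \pmod 2$. The sequence
\begin{equation}
\label{e:ses}
0\longrightarrow K_i(J(G))\longrightarrow K_i(C^*(G))\longrightarrow K_i(C^*_r(G))\longrightarrow0
\end{equation}
is exact, and the monomials which are not tempered index a basis of $K_i(J(G))$.
\end{theorem}

The indexing has a concrete meaning. We filter $C^*(G)$ by explicit ideals. Each admissible $\frm$ gives a direct summand of a subquotient, Morita equivalent to $C_0(\R^{\dim\frm})$, and the corresponding basis element is a lift of its Bott generator.

For the special linear groups we need a little more notation. If $\F=\C$, define the \emph{charge} of a symbol to be its label times its size, and extend additively. If $\F=\R$, let $\theta$ be the involution of monomials that exchanges the labels $+$ and $-$. When $\theta\frm=\frm$, let $2q(\frm)$ be the total dimension of the factors of $\frm$ with label $+$ or $-$.

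\begin{theorem}
\label{t:sl}
Let $G=\SL(n,\F)$. Then $K_*(C^*(G))$ is the direct sum of the following contributions from admissible monomials of size $n$, with degrees read modulo $2$.
\begin{enumerate}
\item[(a)] For $\F=\C$, each $\frm$ with charge in $\{0,\dots,n-1\}$ contributes $\Z$ in degree $\dim\frm-1$.
\item[(b)] For $\F=\R$, each pair $\{\frm,\theta\frm\}$ with $\frm\ne\theta\frm$ contributes $\Z$ in degree $\dim\frm-1$. Each $\frm=\theta\frm$ contributes in degree $\dim\frm-q(\frm)-1$; the contribution is $\Z^2$ if $q(\frm)$ is even and $\Z$ if $q(\frm)$ is odd.
\end{enumerate}
The sequence \eqref{e:ses} is exact, and $K_*(J(G))$ is the sum of the contributions of the monomials which are not tempered.
\end{theorem}

For $\SL(3,\F)$ the kernel of $\lambda_*$ is thus a single copy of $\Z$. For $\SL(4,\R)$ it is $\Z$ in degree $0$ and $\Z^3$ in degree $1$ (Example \ref{e:sl4}). For every $n\ge4$ the monomials $x_{a,n-1}x_{b,1}$ give odd classes in the kernel. So from $n=4$ on, the projections attached to isolated representations no longer account for the failure of $\lambda_*$ to be injective.

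As far as we know, earlier computations for groups with property (T) concern groups of small rank. Fell's description \cite{fe} of the dual of $\SL(3,\C)$ is the starting point for that group; see Valette \cite{va1,va2}. The closest precedent is the note of Pierrot \cite{pi}, who applied parabolic induction, in the form of a Hilbert module, to the $K$-theory of the full $C^*$-algebras of small complex special linear groups. We use the same module. Reading off the topology of the dual from the ends of complementary series is an idea of Fell and Mili\v ci\'c \cite{fe,mi}, carried out for $p$-adic $\GL(n)$ by Tadi\'c \cite{t1}.

Our proof rests on the classification of the unitary dual by Vogan and Tadi\'c. We cut the dual into strata, each of which is a Euclidean space or has trivial $K$-theory. The Euclidean strata correspond to admissible monomials. What has to be shown is that all the connecting homomorphisms between them vanish, although the strata are glued together in a highly non-Hausdorff way. For a single complementary series we check this by hand (Section \ref{s:hulls}). A general Euclidean stratum is irreducibly induced from such elementary strata of smaller groups, and induction acts on its $K$-theory as a map of nonzero degree. This transports the vanishing to the larger group (Proposition \ref{p:key}).

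Section \ref{s:complex} carries this out over $\C$. Section \ref{s:real} treats $\R$, where two complementary series can share an endpoint, and where passing to $\SL(n,\R)$ requires equivariant $K$-theory.

The absence of torsion is an outcome of the computation, and we do not know a conceptual reason for it.

\begin{question}
Is $K_*(C^*(G))$ free abelian for every connected linear real reductive group $G$?
\end{question}

\section{background}
\label{s:back}

\subsection{General notation}
Write $G_n=\GL(n,\F)$ and $A_n=C^*(G_n)$. This is a separable $C^*$-algebra of type I, so the topology of its spectrum $\wh G_n$ is determined by sequences. A locally closed subset $X\subset\wh G_n$ is the spectrum of a subquotient $A(X)$ of $A_n$.

Put $\nu=|\det|$ if $\F=\R$ and $\nu=|\det|^2$ if $\F=\C$. We write $\pi\times\pi'$ for normalized parabolic induction, and set
\[
X\cdot X'=\{\pi\times\pi' : \pi\in X,\ \pi'\in X'\}.
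\]
Throughout, $\Gamma$ is the trivial group or a group $\{1,\theta\}$ of order two. The second case is not needed until Section \ref{s:sign}.

\subsection{The unitary dual}
\label{s:dual}
Define the \emph{Speh representation} $u(a,k)$ of $G_{kd(a)}$ as follows. If $\F=\C$, it is the character $(\det/|\det|)^a$. If $\F=\R$, then $u(+,k)$ is trivial and $u(-,k)=\sgn\circ\det$. For $a\geq 1$, $u(a,k)$ is the Langlands quotient of
\[
D_a\nu^{(k-1)/2}\times D_a\nu^{(k-3)/2}\times\dots\times D_a\nu^{-(k-1)/2},
\]
where $D_a$ is the discrete series of $\GL(2,\R)$ with infinitesimal character $(a/2,-a/2)$. For a Speh representation $u$ put
\[
\sigma(u,s)=u\nu^{s}\times u\nu^{-s},
\]
\[
L(u)=\{u\nu^{it}: t\in\R\},\qquad S(u)=\{\sigma(u,s)\nu^{it}: 0<s<1/2,\ t\in\R\}.
\]
When $u=u(a,k)$ we also write $L(a,k)$ and $S(a,k)$. We call the members of these sets \emph{primes}. Distinct parameters give inequivalent primes.

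\begin{theorem}[\cite{vo,t2}; see also \cite{br}]
\label{t:dual}
Every product of primes is irreducible and unitary. Every member of $\wh G_n$ is a product of primes, in a way that is unique up to order.
\end{theorem}

The tempered representations, which form the spectrum of $C^*_r(G_n)$, are the products of primes from the sets $L(a,1)$.

\subsection{Ends of complementary series}
For $u=u(a,k)$ define
\begin{align*}
\alpha(u)&=u(a,k+1)\times u(a,k-1),\\
\beta(u)&=
\begin{cases}
u(1,k)&\text{if $\F=\R$ and $a=\pm$,}\\
u(2,k)\times u(+,k)\times u(-,k)&\text{if $\F=\R$ and $a=1$,}\\
u(a+1,k)\times u(a-1,k)&\text{otherwise.}
\end{cases}
\end{align*}
A factor $u(a,0)$ is to be omitted, so that $\alpha(u(a,1))=u(a,2)$.

\begin{theorem}[{see \cite[Section 14]{br}}]
\label{t:ends}
The representation $\sigma(u,1/2)$ has length two, with composition factors $\alpha(u)$ and $\beta(u)$.
\end{theorem}

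For the occurrence of $u(1,k)$ when $a=\pm$, see also \cite{ss}.

\subsection{Limits of representations}
Write $\Theta_\pi$ for the distribution character of $\pi$. The character of $u_1\nu^{z_1}\times\dots\times u_\ell\nu^{z_\ell}$ depends continuously on $z\in\C^\ell$.

\begin{prop}
\label{p:fell}
Let $(\pi_j)$ be a sequence in $\wh G_n$.
\begin{enumerate}
\item[(i)] If $\pi_j\to\pi$, then the infinitesimal character of $\pi_j$ tends to that of $\pi$.
\item[(ii)] Suppose that $\Theta_{\pi_j}\to\Theta_{\tau_1}+\dots+\Theta_{\tau_m}$ pointwise on $C_c^\infty(G_n)$, with $\tau_i\in\wh G_n$. Then the limits of $(\pi_j)$ are exactly the $\tau_i$.
\item[(iii)] In the setting of (ii), let $e$ be the multiplier of $A_n$ that projects onto a finite set of types of a maximal compact subgroup. Then $\operatorname{tr}\pi_j(ebe)\to\sum_i\operatorname{tr}\tau_i(ebe)$ for all $b\in A_n$.
\end{enumerate}
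\end{prop}

\begin{proof}
In (i), a nonzero matrix coefficient of $\pi$ is a locally uniform limit of matrix coefficients of the $\pi_j$, and these are eigendistributions for the center of the enveloping algebra. Part (ii) is the theorem of Fell and Mili\v ci\'c \cite{fe,mi}. Part (iii) holds by hypothesis for $b\in C_c^\infty(G_n)$. It extends to $A_n$ by density, because the rank of $\pi(e)$ is bounded on $\wh G_n$ by Harish-Chandra's theorem.
\end{proof}

\subsection{Parabolic induction and $K$-theory}
The following construction is found in \cite{pi,cl}.

\begin{lemma}
\label{l:module}
Let $n=n_1+\dots+n_\ell$, let $Z_i\subset\wh G_{n_i}$ be closed, and put $B=\bigotimes_iA(Z_i)$. There are a countably generated Hilbert $B$-module $E$ and a homomorphism $\phi:A_n\to\caK(E)$ such that
\[
E\otimes_B(\pi_1\otimes\dots\otimes\pi_\ell)\simeq\pi_1\times\dots\times\pi_\ell\qquad(\pi_i\in Z_i).
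\]
If $\F=\R$, if $\theta$ acts by multiplication by $\sgn\circ\det$, and if the $Z_i$ are $\theta$-stable, then $(E,\phi)$ is equivariant.
\end{lemma}

\begin{proof}
Let $MN$ be the standard parabolic subgroup with $M=\prod G_{n_i}$. By the imprimitivity theorem \cite{gr}, unitary induction is implemented by a Hilbert $C^*(MN)$-module, a completion of $C_c(G_n)$, whose algebra of compact operators is $C_0(G_n/MN)\rtimes G_n$. Since $G_n/MN$ is compact, $A_n$ maps into this algebra. Push the module forward along the surjections $C^*(MN)\to C^*(M)\to B$. The action of $\theta$ on $E$ comes from multiplication by $\sgn\circ\det$ on $C_c(G_n)$.
\end{proof}

\subsection{Algebras of continuous trace}
Algebras in this subsection are separable, and spaces are locally compact, second countable and Hausdorff. We refer to \cite{rw} for Dixmier--Douady theory. Topological $K$-theory is taken with compact supports.

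\begin{lemma}
\label{l:ct}
Let $C$ and $D$ be $\Gamma$-algebras of continuous trace with contractible spectra $X$ and $Y$.
\begin{enumerate}
\item[(i)] $C$ is equivariantly Morita equivalent, over $X$, to $C_0(X)$. Hence $K^\Gamma_*(C)\simeq K_\Gamma^*(X)$.
\item[(ii)] Let $C$ act equivariantly by compact operators on a Hilbert $D$-module. Suppose each $y\in Y$ induces an irreducible representation $f(y)$ of $C$, where $f:Y\to X$ is continuous and proper. Then the resulting map $K_\Gamma^*(X)\to K_\Gamma^*(Y)$ is $f^*$ followed by an automorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Since $H^3(X,\Z)=0$, we may stabilize and assume that $C=C_0(X,\caK(\mathcal H))$. Since $H^2(X,\Z)=0$, the involution has the form
\[
(\theta g)(x)=v(x)g(\theta x)v(x)^*
\]
with $v$ unitary and strongly continuous. The function $z(x)=v(x)v(\theta x)$ is scalar and $\theta$-invariant. It has a continuous logarithm. The difference $\log z\circ\theta-\log z$ is constant and odd under $\theta$, hence zero. Dividing $v$ by $\exp(\frac12\log z)$, we arrange $z=1$. Then $v$ makes $C_0(X,\mathcal H)$ an equivariant imprimitivity bimodule.

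(ii) By (i) we may take $C=C_0(X)$ and $D=C_0(Y)$. The module then has one-dimensional fibers. So it is the space of sections of an equivariant line bundle, on which $C$ acts through $f$.
\end{proof}

Call a $\Gamma$-space $X$ \emph{null} if it is contractible and there is a proper equivariant map $h:X\times[0,\infty)\to X$ with $h(x,0)=x$. Such a map contracts $C_0(X)$ equivariantly to zero. So by Lemma \ref{l:ct}(i), an algebra of continuous trace with null spectrum has $K^\Gamma_*=0$. We use three sources of null spaces.
\begin{enumerate}
\item[(N1)] A closed convex cone $X$ with a linear action, provided $X$ is not a linear subspace. Choose $v\in X$ with $-v\notin X$. Then $v+\theta v$ has the same property, and we take $h(x,t)=x+t(v+\theta v)$. An example is $\Sym^m\R=\{t_1\le\dots\le t_m\}$ for $m\ge2$.
\item[(N2)] The $m$th symmetric power of a null space, $m\geq1$. Likewise, the square of a null space, with $\theta$ exchanging the factors.
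\item[(N3)] The product of a null $\Gamma$-space and a contractible $\Gamma$-space.
\end{enumerate}

\subsection{Filtered algebras}
\begin{lemma}
\label{l:filt}
Let $(I_r)_{r\in\Z}$ be an increasing family of invariant ideals of a $\Gamma$-algebra $A$, with dense union and with $I_r=0$ for $r\ll0$. Suppose that
\begin{equation}
\label{e:inj}
K^\Gamma_*(I_r/I_{r-1})\longrightarrow K^\Gamma_*(A/I_{r-1})\quad\text{is injective for all $r$.}
\end{equation}
Let $J$ be an invariant ideal, possibly $A$ itself. Put $J_r=J\cap I_r$, and suppose that each $J_r/J_{r-1}$ is a direct summand of $I_r/I_{r-1}$. Then $K^\Gamma_*(J)\to K^\Gamma_*(A)$ is injective. Moreover $K^\Gamma_*(J)$ is the increasing union of the groups $K^\Gamma_*(J_r)$, whose successive quotients are the groups $K^\Gamma_*(J_r/J_{r-1})$.
\end{lemma}

\begin{proof}
We show by induction that $K^\Gamma_*(J_r)\to K^\Gamma_*(A)$ is injective. By \eqref{e:inj}, a class in the kernel has zero image in $K^\Gamma_*(J_r/J_{r-1})$. So it comes from a class in $K^\Gamma_*(J_{r-1})$, which is zero by induction. It follows that $K^\Gamma_*(J_{r-1})\to K^\Gamma_*(J_r)$ is injective in both degrees, so the six-term sequences break into short exact sequences. Continuity of $K$-theory gives the rest.
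\end{proof}

\section{details for $\GL(n,\C)$ and $\SL(n,\C)$}
\label{s:complex}
In this section $\F=\C$ and $\Gamma$ is trivial.

\subsection{Pieces and strata}
Partition the set of primes into \emph{pieces} of three kinds:
\begin{enumerate}
\item[(i)] the \emph{lines} $L(a,k)\simeq\R$, for $k\ne2$;
\item[(ii)] the \emph{planes} $S(a,k)\simeq(0,1/2)\times\R$, for $k\ge2$;
\item[(iii)] the \emph{half-planes} $H(a)=S(a,1)\cup L(a,2)\simeq(0,1/2]\times\R$.
\end{enumerate}
In (iii), $u(a,2)\nu^{it}$ is placed at the point $(1/2,t)$.

Given a finite multiset of pieces, in which $P$ occurs $m_P$ times, the product of its members is a subset of some $\wh G_n$. We call this subset a \emph{stratum}. By Theorem \ref{t:dual} the strata partition $\wh G_n$, and each is in bijection with
\begin{equation}
\label{e:stratum}
\prod_P\Sym^{m_P}(P).
\end{equation}
We refer to the topology of \eqref{e:stratum} as the parameter topology. In it every stratum is contractible. A product $X_1\cdots X_\ell$ of strata is a stratum, and the multiplication map onto it from $X_1\times\dots\times X_\ell$ is continuous and proper.

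A stratum that involves a half-plane or a repeated line is null, by (N1)--(N3). Let $x_{a,k}$ denote the line $L(a,k)$, and $y_{a,k}$ the plane $S(a,k)$. Then the remaining strata correspond exactly to the admissible monomials. Write $X_\frm$ for the stratum of $\frm$. Identifying $\Sym^m\C$ with the space of monic polynomials of degree $m$, we see that
\[
X_\frm\simeq\R^{\dim\frm}.
\]

\subsection{Weights}
\label{s:weights}
We now order the strata. Put $c(0)=0$ and $c(k)=2(k-1)(k-2)$ for $k\ge1$. The second difference $c(k+1)-2c(k)+c(k-1)$ is $0$ for $k=1$ and $4$ for $k\ge2$. Set
\begin{equation}
\label{e:v}
v(u(a,k))=2c(k)+k(a^2-1),
\end{equation}
and extend $v$ additively to products of Speh representations. Then $v(\alpha(u))-2v(u)$ is twice the second difference of $c$, and $v(\beta(u))-2v(u)=2k$. Hence:
\begin{enumerate}
\item[(W)] For $\gamma\in\{\alpha(u),\beta(u)\}$ we have $v(\gamma)\ge2v(u)$. Equality holds exactly when $\gamma$ is a prime in the piece containing $S(u)$.
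\end{enumerate}
Define the \emph{weight} $w$ of a prime to be $v(u)+1$ on $L(u)$ and $2v(u)+1$ on $S(u)$. Extend $w$ additively to all of $\wh G_n$. By (W) it is constant on pieces, hence on strata. For fixed $n$ and $r$, only finitely many strata have weight at most $r$.

\begin{lemma}
\label{l:piece}
Let $(\rho_j)$ be a sequence in a piece $P$, with bounded twisting parameters $t_j$. After passing to a subsequence, the parameters converge, and $\Theta_{\rho_j}$ tends to a finite sum of irreducible unitary characters. If $\rho_j$ converges in the parameter topology to some $\rho\in P$, then $\Theta_\rho$ occurs once in the sum and all other terms have weight greater than $w(P)$. Otherwise all terms have weight greater than $w(P)$.
\end{lemma}

\begin{proof}
We may assume that the $\rho_j$ all lie in one $L(u)$, when there is nothing to prove, or that $\rho_j=\sigma(u,s_j)\nu^{it_j}$ with $s_j\to s\in[0,1/2]$. The case $0<s<1/2$ is clear. If $s=0$, the limit is a twist of $u\times u$, of weight $2v(u)+2=w(P)+1$. If $s=1/2$, apply Theorem \ref{t:ends} and (W).
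\end{proof}

\subsection{The topology of the strata}
Put $U_r=\{\pi\in\wh G_n:w(\pi)\le r\}$.

\begin{prop}
\label{p:top}
\begin{enumerate}
\item[(i)] $U_r$ is open, and each stratum of weight $r$ is closed in $U_r$.
\item[(ii)] On each stratum $X$ the Fell topology is the parameter topology, and $A(X)$ has continuous trace.
\item[(iii)] If $Z\subset\wh G_n$ and $Z'\subset\wh G_{n'}$ are closed, then so is $Z\cdot Z'$.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $\pi_j\to\tau$ in $\wh G_n$. By Proposition \ref{p:fell}(i), the labels and twisting parameters of the prime factors of the $\pi_j$ are bounded. Pass to a subsequence which lies in one stratum $X$, and along which each prime factor behaves as in Lemma \ref{l:piece}. Then $\Theta_{\pi_j}$ tends to the product of the limits of the factors. Expand this product. All its terms are irreducible by Theorem \ref{t:dual}, and $\tau$ is one of them by Proposition \ref{p:fell}(ii). If $\pi_j$ converges to some $\pi\in X$ in the parameter topology, then $\pi$ occurs exactly once. Every other term has weight greater than $w(X)$.

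This proves (i). It also shows that Fell convergence within $X$ implies convergence of parameters. The converse follows from the same expansion and Proposition \ref{p:fell}(ii). For (iii), group the prime factors into those coming from $Z$ and those coming from $Z'$. The expansion exhibits $\tau$ as the product of a limit of a sequence in $Z$ and a limit of a sequence in $Z'$.

Finally let $r=w(X)$, let $b\in A(U_r)$ be positive, and take $e$ as in Proposition \ref{p:fell}(iii). Representations of weight greater than $r$ annihilate $ebe$. So $\pi\mapsto\operatorname{tr}\pi(ebe)$ is finite and continuous on $X$. Since $ebe\to b$ as $e$ increases, $A(X)$ has continuous trace.
\end{proof}

Write $I_r=A(U_r)$. The proposition gives a finite direct sum decomposition
\begin{equation}
\label{e:layer}
I_r/I_{r-1}=\bigoplus_{w(X)=r}A(X).
\end{equation}
By Lemma \ref{l:ct}(i), each $X_\frm$ contributes $\Z$ in degree $\dim\frm$ to the $K$-theory of \eqref{e:layer}. The other strata contribute nothing.

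\subsection{Hulls}
\label{s:hulls}
To verify \eqref{e:inj}, we enlarge a stratum to a closed set without changing its $K$-theory.

\begin{definition}
\label{d:hull}
A \emph{hull} of a stratum $X\subset\wh G_n$ is a closed subset $Z\subset\wh G_n$ with a finite partition into \emph{parts}. One part is $X$. Every other part is a null space, and is a closed subset of a stratum of weight greater than $w(X)$.
\end{definition}

Let $\gamma$ be one of $u\times u$, $\alpha(u)$, $\beta(u)$, and suppose it has at least two Speh factors. Write $\gamma=u_1\times\gamma'$, where $u_1$ is the first factor in the formula defining $\gamma$. Put
\[
T(\gamma)=\{u_1\nu^{it}\times\gamma'\nu^{it'}:t\ge t'\}.
\]
By Propositions \ref{p:fell} and \ref{p:top}, this set is closed in $\wh G_n$ and homeomorphic to a closed half-plane. It lies in the stratum of $\gamma$ and contains every twist $\gamma\nu^{it}$.

\begin{lemma}
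\label{l:hull}
Every line and every plane has a hull.
\end{lemma}

\begin{proof}
A line is closed, so it is its own hull. The closure of a plane $S(u)$ is obtained by adding the twists of $u\times u$, $\alpha(u)$ and $\beta(u)$. These have greater weight. Since $k\ge2$, each of them has two Speh factors. Therefore
\begin{equation}
\label{e:hull}
S(u)\sqcup T(u\times u)\sqcup T(\alpha(u))\sqcup T(\beta(u))
\end{equation}
is a hull.
\end{proof}

The next result carries this information to larger groups.

\begin{prop}
\label{p:key}
Let $X_1,\dots,X_\ell$ be strata which have hulls. Put $X=X_1\cdots X_\ell\subset\wh G_n$ and $r=w(X)$. Suppose that the multiplication map
\[
f:X_1\times\dots\times X_\ell\longrightarrow X
\]
induces an injection $f^*$ in $K$-theory. If $\xi\in K_*(I_r/I_{r-1})$ maps to zero in $K_*(A_n/I_{r-1})$, then the component of $\xi$ in $K_*(A(X))$ is zero.
\end{prop}

\begin{proof}
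Let $Z_i$ be a hull of $X_i$. By Proposition \ref{p:top}(i), $X_i$ is open in $Z_i$. So $B^0=\bigotimes A(X_i)$ is an ideal of $B=\bigotimes A(Z_i)$.

The spectrum of $B/B^0$ is the disjoint union of the products $R_1\times\dots\times R_\ell$ of parts, where $R_i\ne X_i$ for some $i$. Each product is null by (N3). Filter $B/B^0$ by total weight. By Proposition \ref{p:top}, the subquotients are finite direct sums of the algebras $\bigotimes A(R_i)$, and these have continuous trace. Hence $K_*(B/B^0)=0$, and $K_*(B^0)\to K_*(B)$ is an isomorphism.

Take $\phi:A_n\to\caK(E)$ from Lemma \ref{l:module}. An irreducible representation of $B$ induces irreducibly to $G_n$, and weights add. The induced representation lies in $X$ if we start in the spectrum of $B^0$, and has weight greater than $r$ otherwise. It follows that $\phi$ annihilates $I_{r-1}$ and maps $I_r$ into $\caK(EB^0)$. It also follows that, on $I_r/I_{r-1}$, it factors through the summand $A(X)$. We obtain a commutative diagram
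\[
\begin{array}{ccccc}
K_*(I_r/I_{r-1})&\longrightarrow&K_*(A(X))&\stackrel{\phi_*}{\longrightarrow}&K_*(B^0)\\[2pt]
\downarrow&&&&\downarrow{\scriptstyle\simeq}\\[2pt]
K_*(A_n/I_{r-1})&\multicolumn{3}{c}{\xrightarrow{\hspace{1.5cm}\phi_*\hspace{1.5cm}}}&K_*(B).
\end{array}
\]
By Lemma \ref{l:ct}(ii), the upper map $\phi_*$ is $f^*$ up to an automorphism. So it is injective, and the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{t:gl} for $\F=\C$}
\label{s:gl-proof}
Let $\frm$ be admissible, and write $X_\frm=P_1\cdots P_\ell$ as a product of lines and planes. These have hulls by Lemma \ref{l:hull}. No line is repeated, so the multiplication map is a product of identity maps of $\R$ and quotient maps $\C^m\to\Sym^m\C$. It is thus a proper map of Euclidean spaces of degree $\pm\prod_Pm_P!\ne0$, and it is injective in $K$-theory. Proposition \ref{p:key}, applied to each admissible $\frm$, now gives \eqref{e:inj}.

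The tempered dual is a union of strata. So by \eqref{e:layer}, Lemma \ref{l:filt} applies to $J=A_n$ and to $J=J(G_n)$. In both cases the successive quotients are free abelian on the relevant admissible monomials, and lifts of their generators form a basis. The lemma also shows that $K_*(J(G_n))\to K_*(A_n)$ is injective in both degrees. This is equivalent to the exactness of \eqref{e:ses}. \qed

\subsection{Proof of Theorem \ref{t:sl}(a)}
We have
\[
G_n\simeq\R_{>0}\times\bigl(\SL(n,\C)\times \mathrm U(1)\bigr)/\mu_n,
\]
where $\mu_n$ is the group of $n$th roots of unity. Hence $A_n$ is the direct sum, over $m\in\Z$, of the ideals on which the scalar $z\in\mathrm U(1)$ acts by $z^m$. The $m$th ideal is the tensor product of $C_0(\R)$ with the summand of $C^*(\SL(n,\C))$ on which $z\in\mu_n$ acts by $z^m$. So the ideals with $0\le m<n$ add up to $C_0(\R)\otimes C^*(\SL(n,\C))$, compatibly with the regular representations. On $X_\frm$, the integer $m$ is the charge of $\frm$. Since the filtration by the $I_r$ respects the direct sum, the result follows from Section \ref{s:gl-proof}. \qed

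\section{details for $\GL(n,\R)$ and $\SL(n,\R)$}
\label{s:real}
Now let $\F=\R$. The new feature is that $\beta(u(+,k))=\beta(u(-,k))=u(1,k)$ is a prime. This affects the pieces, the weights and the hulls.

\subsection{Pieces and strata}
The pieces are:
\begin{enumerate}
\item[(i)] the lines $L(a,k)$ with $k\ne2$, other than $L(1,k)$ with $k\ge3$;
\item[(ii)] the planes $S(a,k)$ with $k\ge2$, other than $S(\pm,k)$ with $k\ge3$, together with the planes
\[
Q(k)=S(+,k)\cup L(1,k)\cup S(-,k)\qquad(k\ge3);
\]
\item[(iii)] the half-planes $H(a)=S(a,1)\cup L(a,2)$, for $a\in\Lambda$.
\end{enumerate}
We identify $Q(k)$ with $(-1/2,1/2)\times\R$ by placing $u(1,k)\nu^{it}$ at $(0,t)$ and $\sigma(u(\pm,k),s)\nu^{it}$ at $(\pm(1/2-s),t)$. Its symbol is $y_{+,k}=y_{-,k}$.

Strata are defined as before. Again the admissible monomials index the strata $X_\frm\simeq\R^{\dim\frm}$, and all other strata are null.

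\subsection{Weights}
Keep \eqref{e:v} for $a\ge1$. Let $\epsilon(k)=k$ for $k\le2$ and $\epsilon(k)=0$ for $k\ge3$, and set
\[
v(u(\pm,k))=c(k)-\epsilon(k).
\]
There are three new cases of (W) to check.

For $u=u(\pm,k)$, the number $v(\alpha(u))-2v(u)$ equals $0$, $7$, $2$ for $k=1,2,3$, and equals $4$ for $k\ge4$. For the same $u$,
\[
v(\beta(u))-2v(u)=2\epsilon(k),
\]
which vanishes exactly when $k\ge3$. For $u=u(1,k)$,
\[
v(\beta(u))-2v(u)=3k-2\epsilon(k)>0.
\]
So (W) holds. Define $w$ as in Section \ref{s:weights}; again each $U_r$ contains only finitely many strata. The proofs of Lemma \ref{l:piece} and of Propositions \ref{p:top} and \ref{p:key} used nothing else about $\F$, so these results remain valid.

\subsection{Hulls}
\label{s:real-hulls}
Lines are closed. For $u=u(a,k)$ with $a\ge1$ and $k\ge2$, formula \eqref{e:hull} still gives a hull of $S(u)$. For $k\ge3$ and $u_\pm=u(\pm,k)$, a hull of $Q(k)$ is
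\begin{equation}
\label{e:hullQ}
Q(k)\sqcup\bigsqcup_{\pm}\Bigl(T(u_\pm\times u_\pm)\sqcup T(\alpha(u_\pm))\Bigr).
\end{equation}
There remain the planes $S(u)$ with $u=u(\pm,2)$. Here $\beta(u)=u(1,2)$ is a prime, so $T(\beta(u))$ is not defined. Its twists, however, form the edge of the half-plane $H(1)$, which has greater weight than $S(u)$. With $u'=u(1,1)$, we therefore have the hull
\begin{equation}
\label{e:hullS}
S(u)\sqcup T(u\times u)\sqcup T(\alpha(u))\sqcup H(1)\sqcup T(u'\times u')\sqcup T(\beta(u')).
\end{equation}
The last two parts contain the remaining limit points of $H(1)$.

\subsection{Proof of Theorem \ref{t:gl} for $\F=\R$}
\label{s:real-gl}
We have just shown that every line and every plane has a hull. The argument of Section \ref{s:gl-proof} now applies word for word. In particular \eqref{e:inj} holds in ordinary $K$-theory. \qed

\subsection{The sign character}
\label{s:sign}
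From now on $\Gamma=\{1,\theta\}$, where $\theta$ acts on $A_n$ by multiplication by $\sgn\circ\det$. Let $G_n^+\simeq\R_{>0}\times\SL(n,\R)$ be the identity component of $G_n$. Then $A_n\rtimes\Gamma\simeq C(G_n/G_n^+)\rtimes G_n$, and this is Morita equivalent to $C^*(G_n^+)$ by \cite{gr}. Hence
\begin{equation}
\label{e:shift}
K_i(C^*(\SL(n,\R)))\simeq K^\Gamma_{i+1}(A_n).
\end{equation}
The same holds, compatibly, for the reduced algebras and for the ideals $J$.

On primes, $\theta$ exchanges the labels $+$ and $-$, and fixes every prime with label $a\ge1$. So it permutes the pieces and preserves weights. It acts on $Q(k)$ by a reflection. Every other $\theta$-stable piece is fixed pointwise.

\begin{lemma}
\label{l:eq-strata}
A $\theta$-stable stratum which is not one of the $X_\frm$ is a null $\Gamma$-space. If $\frm=\theta\frm$ is admissible and $q=q(\frm)$, then $K^*_\Gamma(X_\frm)$ is concentrated in degree $\dim\frm-q$. It is $\Z^2$ for $q$ even and $\Z$ for $q$ odd.
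\end{lemma}

\begin{proof}
Group the factors of \eqref{e:stratum} into $\theta$-orbits. A half-plane or a repeated line gives either a null space with trivial action, or the square of a null space with its factors exchanged. So (N2) and (N3) give the first assertion.

Identify $Q(k)$ with $\C$ so that $\theta$ is complex conjugation. Then $\Sym^mQ(k)$ is $\C^m$ with complex conjugation. The other factors with labels $\pm$ are exchanged in pairs. Therefore
\[
X_\frm\simeq\R^{\dim\frm-q}\times\R_{\sgn}^{\,q},
\]
where $\R_{\sgn}$ is the sign representation of $\Gamma$. Equivariant Bott periodicity reduces us to $q=0$ and $q=1$. For a point, $K_\Gamma^*$ is the representation ring $R(\Gamma)\simeq\Z^2$. For $\R_{\sgn}$, use the exact sequence of the pair $([-1,1],\{\pm1\})$. It identifies $K^0_\Gamma$ and $K^1_\Gamma$ with the kernel and cokernel of $\dim:R(\Gamma)\to\Z$.
\end{proof}

\subsection{Equivariant hulls}
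Call a hull of a $\theta$-stable stratum \emph{equivariant} if $\theta$ permutes its parts, and every $\theta$-stable part other than the stratum itself is a null $\Gamma$-space.

Proposition \ref{p:key} holds in $\Gamma$-equivariant $K$-theory when the $X_i$ are $\theta$-stable and have equivariant hulls. Indeed $(E,\phi)$ is then equivariant by Lemma \ref{l:module}. In the spectrum of $B/B^0$, a product $R_1\times\dots\times R_\ell$ is either a null $\Gamma$-space or one of two null spaces exchanged by $\theta$. So $K_*^\Gamma(B/B^0)=0$, and the rest of the proof is unchanged.

\begin{lemma}
\label{l:eq-hull}
The following strata have equivariant hulls:
\begin{enumerate}
\item[(i)] every $\theta$-stable line or plane;
\item[(ii)] $L(+,k)\cdot L(-,k)$, for $k\ne2$;
\item[(iii)] $Q(k)\cdot Q(k)$ for $k\ge3$, and $S(+,2)\cdot S(-,2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (i), the hulls of Section \ref{s:real-hulls} are equivariant. The strata in (ii) are closed.

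For (iii), let $P$ be $Q(k)$ or $S(+,2)$, and let $Z$ be its hull \eqref{e:hullQ} or \eqref{e:hullS}. We claim that $Z\cdot\theta Z$ is an equivariant hull of $P\cdot\theta P$. It is closed by Proposition \ref{p:top}(iii). It is the union of the sets $R\cdot R'$, where $R$ is a part of $Z$ and $R'$ is a part of $\theta Z$. These sets are permuted by $\theta$. Each is closed in a stratum, since multiplication is proper. All but $P\cdot\theta P$ have weight greater than $2w(P)$.

Every part of $Z$ or $\theta Z$ is marked by a kind of prime that occurs in no other part. For a part which is a piece, these are its own members. For $T(\gamma)$, they are the twists of the first factor of $\gamma$. So by unique factorization, a member of $R\cdot R'$ determines the unordered pair $\{R,R'\}$. Thus the sets $R\cdot R'$ partition $Z\cdot\theta Z$. It remains to see that each of them other than $P\cdot\theta P$ is null for its stabilizer.

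Suppose first that $R\ne R'$. Then $R\times R'\to R\cdot R'$ is injective. This is clear when $R$ and $R'$ involve no common prime. The only other case is that of $T(\alpha(u(\pm,2)))$ and $T(\beta(u(1,1)))$, which both involve twists of $u(\pm,1)$. There the parameter $t'$ of $T(\beta(u(1,1)))$ is read off from the twist of $u(\mp,1)$, and the other parameters are then determined. So $R\cdot R'\simeq R\times R'$ is the product of a half-plane with a plane or a half-plane. Its stabilizer acts trivially or exchanges the factors, and (N1) applies.

Suppose next that $R=R'$. Then the stabilizer acts trivially. If $R=H(1)$, then $R\cdot R=\Sym^2H(1)$. If $R=T(u\times u)$, then $R\cdot R\simeq\Sym^4\R$. For any other $R=T(\gamma)$, sorting the parameters gives
\[
R\cdot R\simeq\{(t_1,t_2,t_1',t_2'): t_1\le t_2,\ \ t_1'\le t_2',\ \ t_1'\le t_1,\ \ t_2'\le t_2\}.
\]
These spaces are null by (N1) and (N2).
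\end{proof}

\subsection{Proof of Theorem \ref{t:sl}(b)}
The $\Gamma$-equivariant $K$-theory of \eqref{e:layer} is a sum over the orbits of strata. A free orbit $\{X,\theta X\}$ contributes $K_*(A(X))$; the isomorphism is obtained by forgetting the action and projecting. The contribution of a $\theta$-stable stratum is given by Lemmas \ref{l:ct}(i) and \ref{l:eq-strata}. After the shift \eqref{e:shift}, these are the free abelian groups listed in the theorem. So by Lemma \ref{l:filt} it suffices to prove \eqref{e:inj}.

Suppose that $\xi\in K^\Gamma_*(I_r/I_{r-1})$ maps to zero in $K^\Gamma_*(A_n/I_{r-1})$. By Section \ref{s:real-gl}, the underlying nonequivariant class is zero. Hence the components of $\xi$ on free orbits vanish.

Now let $\frm=\theta\frm$ be admissible. Write $X_\frm=X_1\cdots X_\ell$ with factors taken from Lemma \ref{l:eq-hull}, as follows. Pieces that are fixed pointwise are taken one at a time. Pieces that are moved by $\theta$ are taken in pairs $P\cdot\theta P$. If $Q(k)$ occurs $m$ times, we take $\lfloor m/2\rfloor$ factors $Q(k)\cdot Q(k)$, and one factor $Q(k)$ if $m$ is odd. Let $f$ be the multiplication map. We claim that $f$ and its restriction $f^\theta$ to the fixed point sets both have nonzero degree.

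The map $f$ is a product of identity maps and of maps that multiply monic complex polynomials. The latter are finite, surjective and holomorphic, so $\deg f\ne0$. The map $f^\theta$ has the same form, except in the factors coming from the planes $Q(k)$. There it multiplies $\lfloor m/2\rfloor$ monic real quadratic polynomials and at most one monic real linear polynomial. Take a monic real polynomial of degree $m$ with distinct roots, at most one of them real. It is a regular value, because its factors are coprime. Its preimages differ by permutations of the quadratic factors, and these preserve orientation. So the degree is $\pm\lfloor m/2\rfloor!$, which proves the claim.

For a $\Gamma$-space $Y$ of the kind at hand there is a natural isomorphism \cite{as}
\[
K_\Gamma^*(Y)\otimes\Q\simeq\bigl(K^*(Y)\otimes\Q\bigr)^\Gamma\oplus\bigl(K^*(Y^\theta)\otimes\Q\bigr).
\]
So $f^*$ is injective on $K_\Gamma^*(X_\frm)\otimes\Q$. Since $K_\Gamma^*(X_\frm)$ is torsion-free by Lemma \ref{l:eq-strata}, $f^*$ is injective on that group as well. The equivariant form of Proposition \ref{p:key} now shows that the component of $\xi$ on $X_\frm$ vanishes. Hence $\xi=0$. \qed

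\begin{example}
\label{e:sl4}
For $\SL(2,\R)$ every admissible monomial is tempered. Each $x_{a,1}$ with $a\geq 1$ contributes $\Z^2$ to $K_0$, corresponding to a pair of discrete series. The monomial $x_{+,1}x_{-,1}$ contributes one more copy of $\Z$. This recovers the known answer.

For $\SL(4,\R)$, the $\theta$-orbits of admissible monomials which are not tempered are represented by
\[
x_{+,4},\qquad x_{+,3}x_{+,1},\qquad x_{+,3}x_{-,1},\qquad y_{+,2}.
\]
The first gives the class of the Kazhdan projection, which generates the kernel of $\lambda_*$ on $K_0$. The other three give a basis of the kernel on $K_1$.
\end{example}

\end{document}
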